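# Finite generation and the minimal model program for arbitrary foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a log canonical foliation on a complex projective klt variety $X$, of any rank and dimension. We prove that $tK_{\mathcal F}+(1-t)K_X$ has a good minimal model whenever it is big and $0\le t<1$. More generally, we prove the conjecture of Cascini–Han–Liu–Meng–Spicer–Svaldi–Xie on canonical models of klt adjoint foliated structures for all rational $t$. For $K_{\mathcal F}$ itself we prove the base point free, cone and contraction theorems, and the existence of flips and Mori fibre spaces. We assume neither algebraic integrability nor a resolution of the singularities of $\mathcal F$.

## 1. Introduction

All varieties are normal and projective over $\mathbb C$. Divisors have real coefficients unless stated otherwise.

An *adjoint foliated structure* $\mathfrak A=(X,\mathcal F,B,t)$ consists of a foliation $\mathcal F$ on $X$, a divisor $B\ge0$ and a number $t\in[0,1]$ such that
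$$K_{\mathfrak A}=tK_{\mathcal F}+(1-t)K_X+B$$
is $\mathbb R$-Cartier. On a resolution $\pi:Y\to X$, write $\pi^*K_{\mathfrak A}=tK_{\mathcal F_Y}+(1-t)K_Y+B_Y$. The log discrepancy of a prime divisor $E\subset Y$ is
$$a_{\mathfrak A}(E)=t\,\iota(E)+1-t-\operatorname{mult}_EB_Y,$$
where $\iota(E)=0$ if $E$ is invariant and $\iota(E)=1$ otherwise. The structure is *lc* if all $a_{\mathfrak A}(E)\ge0$, and *klt* if all $a_{\mathfrak A}(E)>0$. For $t=1$ this gives the usual notion of an lc foliated pair. We call $X$ *potentially klt* if $(X,\Delta)$ is klt for some $\Delta\ge 0$.

### Previous results

The minimal model program (MMP) for foliations has been developed in the following settings.

* On surfaces it is due to McQuillan [M1] and Brunella. Spicer–Svaldi [SS] constructed adjoint canonical models and proved effective birationality for $t$ close to $1$.
* On threefolds it is due to Spicer, Cascini–Spicer [CS1, CS2] and Spicer–Svaldi. Corank one adjoint structures on threefolds are treated in [Co].
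* In rank one and any dimension there are cone theorems (see [BM], [LiM] and their references) and McQuillan's MMP on orbifolds [M2].
* Smooth corank one foliations in any dimension are treated in [CS3].
* For algebraically integrable foliations in any dimension, Liu–Meng–Xie [LMX] proved the base point free and contraction theorems and the existence of flips. Finite generation is proved in [C+] and effective birationality in [CLSS].

In [C+, §2.1, part (2) of the conjecture on good minimal models] it is conjectured that every klt adjoint foliated structure with $t<1$ and $K_{\mathfrak A}$ big has a canonical model. The authors also expect their theorem that Fano foliations live on varieties of Fano type [C+, Theorem C] to hold without algebraic integrability.

### New results

**Theorem A.** *Let $\mathfrak A=(X,\mathcal F,B,t)$ be klt with $t<1$. Assume that $t$ and $B$ are rational or, more generally, that $\inf_Ea_{\mathfrak A}(E)>0$. Then $X$ is potentially klt. If $K_{\mathfrak A}$ is big, then $\mathfrak A$ has a good minimal model and a canonical model, and in the rational case the ring $\bigoplus_mH^0(X,\lfloor mK_{\mathfrak A}\rfloor)$ is finitely generated.*

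In the rational case the log discrepancies have bounded denominators, so their infimum is positive. It is also positive for every real $t<1$ if $X$ is klt, $\mathcal F$ is lc and $B=0$.

**Theorem B.** *Let $\mathfrak A$ be lc, with $t=1$ allowed. Assume that $X$ is potentially klt of dimension $n$, and let $A$ be ample.*

1. *If $K_{\mathfrak A}+A$ is nef, it is semiample.*
2. *$\overline{NE}(X)=\overline{NE}(X)_{K_{\mathfrak A}\ge0}+\sum_j\mathbb R_{\ge0}[C_j]$, where the $C_j$ are rational curves with $0<-K_{\mathfrak A}\cdot C_j\le2n$. Only finitely many of these rays are $(K_{\mathfrak A}+A)$-negative.*
3. *Every $K_{\mathfrak A}$-negative extremal ray can be contracted. If the contraction is small, its flip exists.*
4. *If $X$ is $\mathbb Q$-factorial, one can run a $K_{\mathfrak A}$-MMP with scaling of $A$. It ends with a Mori fibre space if $K_{\mathfrak A}$ is not pseudo-effective. Moreover $K_{\mathfrak A}+A$ has a good minimal model if it is pseudo-effective.*
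5. *If $-K_{\mathfrak A}$ is ample, then $X$ is of Fano type.*

**Theorem C.** *For positive integers $n,k$ there is $m=m(n,k)$ with the following property. If $\mathcal F$ is an lc foliation on a smooth $n$-fold $X$ and $K_X+kK_{\mathcal F}$ is big, then $|m(K_X+kK_{\mathcal F})|$ defines a birational map.*

Three things are not proved here. We do not treat klt structures with irrational coefficients and $\inf a_{\mathfrak A}=0$. We do not show that the $C_j$ are tangent to $\mathcal F$. We do not prove termination for a pseudo-effective $K_{\mathcal F}$ without an ample perturbation.

### Method

Viehweg and Zhang [VZ] study Iitaka fibrations through a divisor $K_Y+D_Y+L_Y$, where $(Y,D_Y)$ is klt and $L_Y$ is nef by semipositivity. Following Fujino–Mori, they rewrite it as a multiple of the log canonical divisor of a klt pair. They then run the ordinary log MMP while lowering a nef threshold [VZ, Lemma 2.2, Proposition 2.7].

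Our argument has a similar shape, although there is no fibration. Put $N=K_{\mathcal F}-K_X$, $D=K_X+tN$ and $c=1/(1-t)$. Then
$$cD=K_X+t(N+cD).$$
The fixed and movable parts of $t(N+cD)$ play the roles of $D_Y$ and $L_Y$. The canonical bundle formula is not available to bound the fixed part. Instead, Theorem 4.1 bounds it by the vanishing order of the form defining $\mathcal F$. The integrability of $\mathcal F$ is never used.

## 2. Preliminaries

We use the MMP for klt pairs [KM, BCHM] freely. We write $a_{Y,\Delta}(E)$ for the log discrepancy of a pair or sub-pair, and $a_Y=a_{Y,0}$. Pull-backs are often suppressed.

In Sections 2–5, $Y$ is smooth of dimension $n$, and $E$ ranges over all prime divisors over $Y$. For a fixed divisor $G$ on $Y$ we have $|\operatorname{ord}_EG|\le Ca_Y(E)$, because log canonical thresholds are positive. Hence the functions $a_Y$ of any two smooth birational models are comparable. They are also comparable to the log discrepancy function of any birational klt pair.

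### Asymptotic multiplicities

For big $Z$ put $\sigma_E(Z)=\inf\{\operatorname{ord}_EG: 0\le G\equiv Z\}$. For pseudo-effective $Z$ put $\sigma_E(Z)=\lim_{x\downarrow0}\sigma_E(Z+xA)$, with $A$ ample.

The function $\sigma_E$ is homogeneous, convex and lower semicontinuous on the pseudo-effective cone, and it vanishes on nef classes [N, III.1]. A closed positive current in a big class $Z$ has generic Lelong number at least $\sigma_E(Z)$ along $E$ [Bo].

**Lemma 2.1.** *Let $Z$ be pseudo-effective, $A$ ample and $\delta>0$. There is $0\le G\sim_{\mathbb R}Z+A$ with $\operatorname{ord}_EG\le\sigma_E(Z)+\delta a_Y(E)$ for all $E$.*

*Proof.* After moving a small ample part of $A$ into $Z$, we may assume that $Z$ is a big $\mathbb Q$-divisor. For divisible $m$, let $J_m$ be the asymptotic multiplier ideal of $mZ$. Subadditivity gives $\operatorname{ord}_EJ_m\le m\sigma_E(Z)$. There is a divisor $P$, independent of $m$, such that $\mathcal O(mZ+P)\otimes J_m$ is globally generated [L, §11.2].

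Let $G_m$ be the divisor of a general section. On a log resolution of $J_m$ its moving part is smooth, so $\operatorname{ord}_EG_m\le m\sigma_E(Z)+a_Y(E)$. For $m\gg0$, take $G=G_m/m+G'$, where $G'\sim_{\mathbb R}A-P/m$ is a general effective divisor with $\operatorname{ord}_EG'\le\frac\delta2a_Y(E)$ for all $E$. ∎

### Twisted forms

Let $N$ be a Cartier divisor and $0\ne\eta\in H^0(Y,\Omega^q_Y\otimes\mathcal O(N))$. If $E$ lies on a smooth model $W\to Y$, let $\lambda_E\ge 0$ be the order of vanishing of $\eta$ at the generic point of $E$, as a section of $\Omega_W^q(\log E)\otimes\mathcal O(N)$.

A foliation of corank $q$ on $Y$ is defined by such a form with no divisorial zeros, where $N=N_Y=K_{\mathcal F_Y}-K_Y$. A divisor $E\subset Y$ is invariant exactly when $\eta$ restricts to zero on it. Hence $\lambda_E=1-\iota(E)$ for $E\subset Y$.

On a higher model $W$, the zero divisor of $\eta$ is $N_Y-N_W$. So $\lambda_E=\operatorname{mult}_E(N_Y-N_W)+1-\iota(E)$ for $E\subset W$. If $Y$ is a resolution of $X$, then $\pi^*K_{\mathfrak A}=K_Y+tN_Y+B_Y$, and we obtain
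$$a_{\mathfrak A}(E)=a_Y(E)-\operatorname{ord}_EB_Y-t\lambda_E\quad\text{for all }E.\tag{2.1}$$

For $0\le t<1$ and a divisor $B$ of any sign on $Y$, we call $(t,B)$ *uniformly klt* if there is $\epsilon>0$ with
$$a(E):=a_Y(E)-\operatorname{ord}_EB-t\lambda_E\ge\epsilon\, a_Y(E)\quad\text{for all }E.$$
We call $\mathfrak A$ uniformly klt if $(t,B_Y)$ is. This does not depend on $Y$.

## 3. Special Fujita approximations

The next lemma is a version of the special Fujita approximations conjectured by C. Li [LiC, Conjecture 4.7] and constructed by Trusiani [T]. We give a short proof by the MMP.

**Lemma 3.1.** *Let $\Theta$ be big on $Y$ and $\delta>0$. There are a smooth birational model $\pi:W\to Y$, an ample divisor $H$ and an effective divisor $G$ with*
$$\pi^*\Theta\equiv H+G,\qquad (K_{W/Y}+G)\cdot H^{n-1}\le\delta H^n.$$
*We may take $\pi$ to be a log resolution of any given divisor.*

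*Proof.* Put $V=\operatorname{vol}\Theta$. Every nef class below is bounded above, in the pseudo-effective order, by a fixed ample class on $Y$. So its mixed intersection numbers with fixed classes on $Y$ are bounded.

For such a nef class $P$, a fixed class $Z$ on $Y$ and $0\le u\le1$, we have
$$\operatorname{vol}(P+uZ)\ge P^n+nu\,Z\cdot P^{n-1}-O(u^2),\tag{3.1}$$
uniformly in $P$, as in [BFJ]. To see this, write $Z=Z_1-Z_2$ with $Z_i$ ample and apply Siu's inequality to the nef classes $P+uZ_1$ and $uZ_2$.

Let $s>0$ be small. Fujita's theorem [L, §11.4] gives a smooth model $Y_1$ on which $\Theta-sK_Y\equiv M+G_1$, with $M$ ample, $G_1\ge0$ and
$$M^n\ge\operatorname{vol}(\Theta-sK_Y)-s^2\ge V-O(s).$$
Put $D=M+sK_{Y_1}$. Since $K_{Y_1/Y}\ge0$, (3.1) gives $\operatorname{vol}D\ge V-O(s)>0$.

By [BCHM], $K_{Y_1}+M/s$ has a minimal model $Y_2$. On any common resolution $W$ we have $D=H+G_2$, where $H$ is nef and pulled back from $Y_2$, and $G_2\ge0$. Both $G_2$ and $K_{W/Y_1}$ are exceptional over $Y_2$, so both have zero intersection with $H^{n-1}$.

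Set $G=G_1+G_2-sK_{Y_1/Y}$, so that $\Theta\equiv H+G$. As $-G$ is $\pi$-nef and $\pi_*G\ge0$, the negativity lemma gives $G\ge0$. Thus $V-O(s)\le H^n\le V$.

Apply (3.1) to $\operatorname{vol}(H+u\Theta)\le(1+u)^nV$ with $u=\sqrt s$. This gives $G\cdot H^{n-1}=O(\sqrt s)$.

Put $k=K_Y\cdot H^{n-1}$. By (3.1),
$$M^n\ge\operatorname{vol}(H-sK_Y)-s^2\ge H^n-nsk-O(s^2).$$
The Khovanskii–Teissier inequality then gives
$$M\cdot H^{n-1}\ge(M^n)^{1/n}(H^n)^{1-1/n}\ge H^n-sk-O(s^2).$$
On the other hand,
$$H^n=D\cdot H^{n-1}=M\cdot H^{n-1}+sk+sK_{W/Y}\cdot H^{n-1}.$$
Hence $K_{W/Y}\cdot H^{n-1}=O(s)$. Choose $s$ small, and then perturb the nef and big divisor $H$ to an ample one by Kodaira's lemma. ∎

## 4. The key estimate

Fix $0\ne\eta\in H^0(Y,\Omega_Y^q\otimes\mathcal O(N))$. Call an effective divisor $S$ *admissible* if there is $R\ge0$ with $K_Y+R\equiv S$ and $a_{Y,R-S}(E)>0$ for all $E$.

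**Theorem 4.1.** *If $S$ is admissible, then $N+S$ is pseudo-effective and*
$$\sigma_E(N+S)\le\operatorname{ord}_ES+\lambda_E\quad\text{for all }E.$$

The pseudo-effectivity is a generic semipositivity statement in the spirit of Miyaoka and Campana–Păun [CP]. The bound on $\sigma_E$ is the new part. The proof uses the Bochner method with regularised volume forms, as in [G], and an auxiliary Monge–Ampère equation as a barrier, in the spirit of Chen–Cheng and [GPT].

*Proof.* Let $A$ be ample and suppose that $\Theta=N+S+A$ is big. We shall prove
$$\text{(i) }\operatorname{vol}\Theta\ge A^n,\qquad\text{(ii) }\sigma_E(\Theta)\le\operatorname{ord}_ES+\lambda_E.$$
By (i) and the continuity of the volume, $N+S+xA$ is then big for every $x>0$. Letting $x\to0$ in (ii) gives the theorem.

**Notation.** Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For each prime divisor $Z_i$, fix a hermitian metric on $\mathcal O(Z_i)$ whose canonical section satisfies $|s_i|\le1$. For $Z=\sum z_iZ_i$, let $\theta_Z$ be the corresponding curvature form, and put
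$$g_{Z,\varepsilon}=\sum z_i\log(|s_i|^2+\varepsilon),\qquad g_Z=g_{Z,0}.$$

On $Y$, choose a Kähler form $\omega_A$ in the class of $A$ and put $\theta=\theta_N+\theta_S+\omega_A$. Let $\mu=e^{g_S-g_R}dV_Y$, where $dV_Y$ is a smooth volume form with Ricci form $\theta_R-\theta_S$. By admissibility, $\mu$ has an $L^p$ density for some $p>1$. Normalise it to have mass $1$.

The $\theta$-psh functions $f$ with $\sup f=0$ form a compact subset of $L^1$ that is bounded in every $L^{p'}$, $p'<\infty$. So there is $C_0$ such that all of them satisfy
$$\int(2-f)\,d\mu\le C_0.\tag{4.1}$$

**Step 1: two Kähler metrics.** Fix $\delta>0$. Take $W,H,G$ from Lemma 3.1 such that $\Gamma=\pi^*(R-S)-K_{W/Y}$ has simple normal crossing support. Then $K_W+\Gamma\equiv0$, and the coefficients of $\Gamma$ are less than $1$. Fix a Kähler form $\omega_W$. In what follows, $\varepsilon>0$ is small depending on these data.

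Let $dV_W$ have Ricci form $\theta_\Gamma$, and let $\mu_\varepsilon$ be the probability measure proportional to $e^{-g_{\Gamma,\varepsilon}}dV_W$. By dominated convergence, $\mu_\varepsilon\to\pi^*\mu$ in $L^p$ for some $p>1$.

By Yau's theorem [Y] there is a Kähler form $\omega$ in the class of $H$ with $\omega^n=H^n\mu_\varepsilon$. For divisors on $W$ put $\beta_Z=\theta_Z+dd^cg_{Z,\varepsilon}$. Then
$$\operatorname{Ric}\omega=\beta_{\pi^*R}-\beta_{\pi^*S}-\beta_{K_{W/Y}}.$$

Let $\rho=\sum\varepsilon/(|s_i|^2+\varepsilon)$, summed over the components of $\pi^*R$, $\pi^*S$, $K_{W/Y}$ and $G$. We have the standard inequality $\beta_{Z_i}\ge\frac{\varepsilon}{|s_i|^2+\varepsilon}\theta_{Z_i}$. So there is $C_W$, independent of $\varepsilon$, such that
$$\tilde\beta_Z:=\beta_Z+C_W\rho\,\omega_W\ge0$$
for each of these four divisors $Z$. In particular,
$$\operatorname{Ric}\omega\ge-\tilde\beta_{\pi^*S}-\tilde\beta_{K_{W/Y}}.\tag{4.2}$$

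By Kołodziej's estimate for $L^p$ densities [K], the normalised potentials of $\omega$ are bounded independently of $\varepsilon$. The Chern–Levine–Nirenberg inequality therefore bounds $\int(-\log|s_i|^2)\,\omega_W\wedge\omega^{n-1}$. Since
$$\frac{\varepsilon}{|s_i|^2+\varepsilon}\le\sqrt\varepsilon+\frac{2\log|s_i|^2}{\log\varepsilon},$$
we get $\int\rho\,\omega_W\wedge\omega^{n-1}\to0$ as $\varepsilon\to 0$.

Put $\gamma=\tilde\beta_{K_{W/Y}}+2\tilde\beta_G+C_W\rho\,\omega_W\ge0$, and write $\operatorname{tr}$ for the trace with respect to $\omega$. By Lemma 3.1, for small $\varepsilon$,
$$\int\operatorname{tr}\gamma\;d\mu_\varepsilon\le3n\delta.\tag{4.3}$$

Define $\psi$ by $\theta+dd^c\psi=\omega+[G]$ and $\sup\psi=0$. It descends to a $\theta$-psh function on $Y$. The function $\tilde\psi=\psi-g_G+g_{G,\varepsilon}$ is smooth on $W$, and
$$\tilde\psi\ge\psi,\qquad\theta+dd^c\tilde\psi=\omega+\beta_G.$$

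Put $h=\log(e+e^{-\tilde\psi})$, so that $1\le h\le2-\psi$. By (4.1) and Hölder's inequality on $W$, we have $\int h\,d\mu_\varepsilon\le C_0+1$ for small $\varepsilon$.

Let $\omega_1$ be the Kähler form in the class of $H$ whose volume form is proportional to $h\,\omega^n$. The arithmetic–geometric mean inequality gives
$$\operatorname{tr}\omega_1\ge n\left(\frac{h}{C_0+1}\right)^{1/n}.\tag{4.4}$$
Define the $\theta$-psh function $\varphi$ by $\theta+dd^c\varphi=\omega_1+[G]$ and $\sup\varphi=0$.

Finally, put $\tilde g=\pi^*g_S-g_{\pi^*S}+g_{\pi^*S,\varepsilon}$. It is smooth, and $\theta_S+dd^c\tilde g=\beta_{\pi^*S}$. It decreases to $\pi^*g_S\le0$ as $\varepsilon\to0$, so $\tilde g\le1$ for small $\varepsilon$.

**Step 2: the Bochner inequality.** For $0\le\kappa\le1$ put
$$w=\log|\eta|_\omega^2+\tilde g-(1+\kappa)\tilde\psi+\kappa\varphi.$$
The function $e^w$ is continuous, and $w$ is smooth where it is finite.

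The mean curvature of $\Omega^q_W$ is induced by $-\operatorname{Ric}\omega$. The two forms $\tilde\beta$ in (4.2) are semipositive. So, away from the zeros of $\eta$, the Bochner inequality gives
$$\operatorname{tr}dd^c\log|\eta|^2_\omega\ge-\operatorname{tr}\big(\theta_N+\tilde\beta_{\pi^*S}+\tilde\beta_{K_{W/Y}}\big).$$
Adding the equations for $\tilde g$, $\tilde\psi$ and $\varphi$, we obtain, where $w$ is finite,
$$\operatorname{tr}dd^cw\ge Q-\operatorname{tr}\gamma,\qquad Q:=\operatorname{tr}\omega_A+\kappa\operatorname{tr}\omega_1-(1+\kappa)n.$$

Let $\chi:\mathbb R\to[0,1]$ be smooth, nondecreasing and zero near $-\infty$. Integration by parts gives $\int\chi(w)\operatorname{tr}dd^cw\;\omega^n\le0$. By (4.3),
$$\int\chi(w)\,Q\,d\mu_\varepsilon\le3n\delta.\tag{4.5}$$

Take $\kappa=0$ and let $\chi\uparrow1$. This gives $A\cdot H^{n-1}\le(1+3\delta)H^n$. By Khovanskii–Teissier,
$$A^n\le(1+3\delta)^nH^n\le(1+3\delta)^n\operatorname{vol}\Theta.$$
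Letting $\delta\to0$ proves (i).

**Step 3: $w$ is bounded above outside a small set.** Fix $0<\kappa\le1$, and consider a point where $Q<1$. There $\pi^*\omega_A\le(2n+1)\omega$. This bounds $|\eta|_\omega$, because $\eta$ is pulled back from $Y$. Also $\kappa\operatorname{tr}\omega_1\le2n+1$, so (4.4) bounds $-\tilde\psi$ from above. Finally $\tilde g\le1$ and $\varphi\le0$.

Hence $w\le T$ at every such point, where $T$ depends on $\kappa$ but not on $\delta$, $W$ or $\varepsilon$. In (4.5), take $\chi=0$ on $(-\infty,T]$ and $\chi=1$ on $[T+1,\infty)$. We get
$$\mu_\varepsilon\{w>T+1\}\le3n\delta.$$

As $\varepsilon\to0$, we have $\mu_\varepsilon\to\mu$ in $L^1$, and $\tilde\psi-\psi\to0$ off $G$. So for small $\varepsilon$ there is a set $U$ with $\mu(U)\ge1-4n\delta$ on which
$$F\,|\eta|_\omega^2\le e^{T+3},\qquad F:=e^{g_S-(1+\kappa)\psi+\kappa\varphi}.\tag{4.6}$$

**Step 4: an $L^2$ bound.** Let $Y'\to Y$ be a smooth model containing $E$ as a smooth divisor, and let $\omega'$ be a Kähler form on $Y'$. On the common open subset of $W$ and $Y'$, simultaneous diagonalisation gives
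$$|\eta|^2_{\omega'}\,\omega'^n\le\binom nq|\eta|_\omega^2\;\omega^q\wedge\omega'^{\,n-q}.$$
Indeed, let $x_i$ be the eigenvalues of $\omega$ relative to $\omega'$, and put $x_I=\prod_{i\in I}x_i$. The inequality then reads $\sum|\eta_I|^2\le(\sum|\eta_I|^2/x_I)(\sum x_I)$.

The integral of $\omega^q\wedge\omega'^{\,n-q}$ is the intersection number $H^q\cdot[\omega']^{n-q}$. It is bounded independently of $W$, because $H$ is nef and bounded above by a fixed ample class on $Y$. So (4.6) gives
$$\int_UF\,|\eta|_{\omega'}^2\,\omega'^n\le C,\tag{4.7}$$
where $C$ is independent of $\delta$ and depends on $\omega'$ only through its class.

Apply this with $\delta=2^{-j}$, obtaining $\psi_j,\varphi_j,U_j$. After passing to a subsequence, $\psi_j$ and $\varphi_j$ converge almost everywhere to $\theta$-psh functions $\psi_\infty$ and $\varphi_\infty$. By Borel–Cantelli, almost every point lies in $U_j$ for all large $j$. Fatou's lemma now gives
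$$\int_{Y'}e^{g_S-(1+\kappa)\psi_\infty+\kappa\varphi_\infty}|\eta|^2_{\omega'}\,\omega'^n\le C\tag{4.8}$$
for all Kähler forms $\omega'$ in a fixed class.

**Step 5: Lelong numbers.** Fix $0<\alpha<1$ and a Kähler form $\omega_0'$ on $Y'$. For small $b>0$, the forms $\omega'_0+b\,dd^c(|s_E|^2+1/k)^\alpha$ are Kähler for all $k\ge1$. Off $E$ they converge to a conic metric. By Fatou's lemma, (4.8) also holds for this metric.

Near a general point of $E=\{z_1=0\}$, the conic metric $\omega'$ is comparable to $|z_1|^{2\alpha-2}|dz_1|^2+\sum_{i>1}|dz_i|^2$. So $|\eta|^2_{\omega'}\omega'^n$ is comparable to
$$\Big(\sum_{1\in I}|\eta_I|^2+|z_1|^{2\alpha-2}\sum_{1\notin I}|\eta_I|^2\Big)dV.$$
By the definition of $\lambda_E$, this is at least a constant times $|z_1|^{2(\lambda_E+\alpha-1)}dV$.

Let $\nu$ and $\nu'$ be the generic Lelong numbers of $\psi_\infty$ and $\varphi_\infty$ along $E$. Then $\nu\ge\sigma_E(\Theta)$. Also $\nu'$ is bounded independently of $\kappa$, since $\Theta-\nu'E$ is pseudo-effective.

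Near a very general point of $E$ we have $\psi_\infty\le\nu\log|z_1|^2+O(1)$ and $\varphi_\infty=\nu'\log|z_1|^2+\varphi'$. Here $\varphi'$ is quasi-psh with zero Lelong number at that point. By (4.8), $|z_1|^{2x}e^{\kappa\varphi'}$ is locally integrable, where
$$x=\operatorname{ord}_ES-(1+\kappa)\nu+\kappa\nu'+\lambda_E+\alpha-1.$$

By Skoda's theorem, every positive power of $e^{-\varphi'}$ is integrable near the point. Hölder's inequality shows that $|z_1|^{2x/p}$ is locally integrable for every $p>1$. Hence $x\ge-1$, and so
$$\sigma_E(\Theta)\le\operatorname{ord}_ES+\lambda_E+\alpha+\kappa\nu'.$$
Letting $\alpha,\kappa\to0$ proves (ii). ∎

## 5. From twisted forms to pairs

Write $B=B^+-B^-$ for the decomposition into positive and negative parts. Put $c=1/(1-t)$, so that $1+tc=c$.

**Theorem 5.1.** *Let $(t,B)$ be uniformly klt on $Y$, with log discrepancy function $a$. Let $A$ be ample and $M$ nef. Suppose that*
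$$D\sim_{\mathbb R}K_Y+tN+B+A+M$$
*is pseudo-effective. For every $\delta\in(0,1)$ there is a divisor $\Delta\ge-cB^-$ such that*
$$K_Y+\Delta+M\sim_{\mathbb R}cD,\qquad a_{Y,\Delta}(E)\ge(1-\delta)a(E)-tc\,\sigma_E(D)\quad\text{for all }E.$$

*Proof.* Let $A'$ be ample and $0\le G\equiv D+A'$. We claim that if $S$ is admissible, then so is
$$S'=G+B^-+tS.$$
By Theorem 4.1, Lemma 2.1 and the uniform klt condition, there is an effective divisor $P\equiv t(N+S)+A+M+A'$ with
$$\operatorname{ord}_EP\le t\operatorname{ord}_ES+t\lambda_E+\tfrac12a(E)\quad\text{for all }E.$$
Put $R'=B^++P$. Then $K_Y+R'\equiv S'$ and $R'-S'=B+P-tS-G$. Hence $a_{Y,R'-S'}\ge a/2>0$, which proves the claim.

Admissible divisors exist: take $(Y,R)$ klt with $K_Y+R$ ample, and any effective $S\equiv K_Y+R$. Starting from one, iterate $S\mapsto S'$. Since $t<1$, the iterates converge to $c(G+B^-)$. Theorem 4.1 and lower semicontinuity give
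$$\sigma_E\big(N+c(D+A'+B^-)\big)\le c\operatorname{ord}_E(G+B^-)+\lambda_E.$$

Take the infimum over $G$, and let $A'\to0$. We find that $\Theta=N+c(D+B^-)$ is pseudo-effective, with
$$\sigma_E(\Theta)\le c\,\sigma_E(D)+c\operatorname{ord}_EB^-+\lambda_E.$$

By Lemma 2.1, choose $0\le P\sim_{\mathbb R}t\Theta+A$ with $\operatorname{ord}_EP\le t\sigma_E(\Theta)+\delta a(E)$ for all $E$. Set $\Delta=B+P-tcB^-$. Then $\Delta\ge-cB^-$ and $K_Y+\Delta+M\sim_{\mathbb R}D+tcD=cD$. The bound on $a_{Y,\Delta}$ follows from the bounds on $\operatorname{ord}_EP$ and $\sigma_E(\Theta)$. ∎

**Corollary 5.2.** *Let $\mathfrak A=(X,\mathcal F,B,t)$ be uniformly klt. Let $P$ be nef and big, let $M$ be nef, and suppose that $L=K_{\mathfrak A}+P+M$ is nef. Fix a prime divisor $E_0$ over $X$. Then there is $\Delta\ge0$ with*
$$K_X+\Delta+M\sim_{\mathbb R}cL,\qquad a_{X,\Delta}\ge\tfrac12a_{\mathfrak A},\qquad a_{X,\Delta}(E_0)\le1+c\,a_{\mathfrak A}(E_0).$$

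*Proof.* Take a resolution $\pi:Y\to X$ containing $E_0$. Write $\pi^*P\sim_{\mathbb R}A+G$, with $A$ ample and $G\ge0$ so small that $\operatorname{ord}_EG\le a_{\mathfrak A}(E)/4$ for all $E$.

Apply Theorem 5.1 to $(t,B_Y+G)$, $D=\pi^*L$ and $\delta=1/4$, obtaining $\Delta_Y$. Since $B_Y^-$ is exceptional, $\Delta=\pi_*\Delta_Y$ is effective. Since $K_Y+\Delta_Y\sim_{\mathbb R}\pi^*(cL-M)$, we have $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$.

The lower bound holds because $\sigma_E(D)=0$. The upper bound follows from $\Delta_Y\ge-cB_Y^-$ and $\operatorname{mult}_{E_0}B_Y^-\le a_{\mathfrak A}(E_0)$. ∎

## 6. The minimal model program

Fix $(X,\mathcal F)$. Call an $\mathbb R$-Cartier divisor $D$ on $X$ *polarised* if, on some resolution $\pi:Y\to X$ and for some $u>0$,
$$u\,\pi^*D\sim_{\mathbb R}K_Y+tN_Y+B+A,\tag{6.1}$$
where $(t,B)$ is uniformly klt, $\pi_*B\ge0$ and $A$ is ample. We may replace $Y$ by any higher smooth model: pull back crepantly, and move a small exceptional divisor from $A$ to $B$.

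There are two sources of polarised divisors.

First, let $\mathfrak A$ be uniformly klt and $P$ big. Writing $\pi^*P$ as ample plus effective shows that $K_{\mathfrak A}+xP$ is polarised for small $x>0$. In particular, $K_{\mathfrak A}$ is polarised if it is big. If $P$ is ample, the effective part can be taken arbitrarily small, so $K_{\mathfrak A}+P$ is polarised.

Second, let $\mathfrak A$ be lc and $(X,\Delta_0)$ klt. For $0<x<1$ put
$$\mathfrak A_x=(X,\mathcal F,(1-x)B+x\Delta_0,(1-x)t).$$
Its log discrepancy function is $(1-x)a_{\mathfrak A}+xa_{X,\Delta_0}$, so it is uniformly klt. For ample $A$ and small $x$,
$$K_{\mathfrak A}+A=K_{\mathfrak A_x}+P\quad\text{with }P\text{ ample}.\tag{6.2}$$
Hence $K_{\mathfrak A}+A$ is polarised.

**Lemma 6.1.** *Let $D$ be polarised.*

1. *If $\phi:X\dashrightarrow X'$ is a $D$-nonpositive birational contraction, then $\phi_*D$ is polarised.*
2. *If $D$ is nef, then a positive multiple of $D$ is $\mathbb R$-linearly equivalent to $K_X+\Delta+H$, with $(X,\Delta)$ klt and $H$ ample. In particular, $D$ is semiample.*
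3. *Let $V$ be a finite-dimensional space of $\mathbb R$-Cartier divisors on $X$. The big divisors $D+P$, for $P$ in a small neighbourhood of $0\in V$, have only finitely many ample models.*

*Proof.* We may assume $u=1$ in (6.1).

(1) Take $Y$ to be a common resolution, with $\pi':Y\to X'$. Then $\pi^*D=\pi'^*\phi_*D+G$, with $G\ge0$ exceptional over $X'$. Replace $B$ by $B-G$. Log discrepancies do not decrease, and $\pi'_*(B-G)=\phi_*\pi_*B\ge0$.

(2) Choose $H$ ample on $X$ with $A-\pi^*H$ ample. Apply Theorem 5.1 with $M=\pi^*H$, and push forward as in Corollary 5.2. Semiampleness follows from the base point free theorem.

(3) We may assume that $D$ is pseudo-effective. Apply Theorem 5.1 with ample part $A/2$ and $M=A/2$. Let $W\to Y$ be a log resolution of $\Delta$, and let $K_W+\Delta_W$ be the pull-back of $K_Y+\Delta$. Put
$$\Gamma=\sum_{E\subset W}\max\{0,\ \operatorname{mult}_E\Delta_W-tc\,\sigma_E(D)\}\,E.$$

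By Theorem 5.1, $(W,\Gamma)$ is klt. We have $\Gamma=\Delta_W+G_1-G_2$, where $G_1=\Delta_W^-$ is exceptional over $X$ and $0\le\operatorname{mult}_EG_2\le tc\,\sigma_E(D)$. On $W$,
$$K_W+\Gamma+\tfrac12A+cP\sim_{\mathbb R}c(D+P)+G_1-G_2.\tag{6.3}$$

Since $t<1$, lower semicontinuity gives $\operatorname{mult}_EG_2\le c\,\sigma_E(D+P)$ when $P$ is small and $D+P$ is big. So $G_2$ lies in the fixed part of $c(D+P)$. An ample model of $D+P$ is therefore an ample model of the left side of (6.3).

The pull-back of $A/2$ is the sum of an ample divisor and an arbitrarily small effective divisor. The assertion now follows from the finiteness of ample models for klt pairs with a fixed ample part [BCHM, Corollary 1.1.5]. ∎

**Proposition 6.2.** *Let $X$ be $\mathbb Q$-factorial and $A$ ample. Suppose that $D+sA$ is polarised for all $s>0$. Then one can run a $D$-MMP with scaling of $A$. It terminates if $D$ is polarised or is not pseudo-effective.*

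*Proof.* Suppose that $X\dashrightarrow X_i$ has been constructed. Let $s_i$ be the least $s\ge0$ such that $D_i+sA_i$ is nef. If $s_i=0$, stop.

Otherwise put $L=D_i+s_iA_i$. The map $X\dashrightarrow X_i$ is $(D+s_iA)$-nonpositive. By Lemma 6.1(1) and (2), we have $uL\sim_{\mathbb R}K_{X_i}+\Delta+H$, with $u>0$, $(X_i,\Delta)$ klt and $H$ ample.

For small $x>0$ the divisor $L-xA_i$ is not nef. So it is negative on one of the finitely many $(K_{X_i}+\Delta+H/2)$-negative extremal rays. Letting $x\to0$, we find such a ray on which $L$ vanishes and $D_i$ is negative.

Contract this ray. If the contraction is a Mori fibre space, stop. Otherwise let $X_{i+1}$ be the divisorial contraction or the flip for the klt pair $(X_i,\Delta)$. This is a step of the $D$-MMP, and $X_{i+1}$ is $\mathbb Q$-factorial.

Suppose that the sequence is infinite, with $s_i\downarrow s_\infty$. Then $D+s_\infty A$ is pseudo-effective, so under either hypothesis it is polarised. Choose a finite-dimensional space $V$ of divisors that contains $A$ and surjects onto $N^1(X)$.

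Take an ample divisor on $X_i$, pull it back to a common resolution, and push it forward to $X$. Let $H_i\in V$ be numerically equivalent to the result. By the negativity lemma, $X_i$ is the ample model of $D+s_iA+xH_i$ for all $x>0$.

By Lemma 6.1(3), only finitely many of the maps $X\dashrightarrow X_i$ are distinct. This is impossible, since the pull-back of $D_i$ strictly decreases at each step. ∎

*Proof of Theorem B.* The divisor $K_{\mathfrak A}+A$ is polarised for every ample $A$. Lemma 6.1(2) gives (1). Applied with $A=-K_{\mathfrak A}$, it gives (5). Statement (4) follows from Proposition 6.2, applied to $K_{\mathfrak A}$ and to $K_{\mathfrak A}+A$, together with Lemma 6.1(1) and (2).

For (2) and (3), let $\xi$ be an exposed $K_{\mathfrak A}$-negative ray, with nef supporting divisor $L$. After rescaling $L$, the divisor $A_0=L-K_{\mathfrak A}$ is ample.

Let $0<\delta<1$. Apply (6.2) to $\delta A_0$, and then Corollary 5.2 with $M=(1-\delta)A_0$. We obtain a klt pair $(X,\Delta)$ and a real number $b$ with
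$$K_X+\Delta\sim_{\mathbb R}(1-\delta)K_{\mathfrak A}+bL.$$

So $\xi$ has a contraction, and the semiample divisor $L$ is pulled back from its target. If the contraction is small, the flip of $K_X+\Delta$ is the flip of $K_{\mathfrak A}$.

By the bound on the length of extremal rays, $\xi$ contains a rational curve $C$ with $-K_{\mathfrak A}\cdot C\le2n/(1-\delta)$. Taking $C$ of minimal degree and letting $\delta\to0$ gives the bound $2n$.

If $\xi$ is $(K_{\mathfrak A}+A)$-negative, then $A\cdot C<2n$. This leaves only finitely many classes. Thus the exposed rays are discrete in the half-space $K_{\mathfrak A}<0$. By Straszewicz's theorem, exposed rays are dense among extremal rays, so every $K_{\mathfrak A}$-negative extremal ray is exposed. As $\overline{NE}(X)$ is the sum of its extremal rays, (2) and (3) follow. ∎

## 7. Klt structures: proofs of Theorems A and C

Without a foliated log resolution, it is not obvious that a klt structure is uniformly klt. We prove this in two steps, under the hypothesis of Theorem A.

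**Lemma 7.1.** *If $\mathfrak A$ is klt, there is a small projective birational morphism $X'\to X$ with $X'$ $\mathbb Q$-factorial and klt.*

*Proof.* Let $\pi:Y\to X$ be a log resolution with exceptional divisors $E_i$. Choose a rational number $u\in(0,1)$ with $u<a_{\mathfrak A}(E_i)$ for all $i$. For sufficiently ample $H$, the divisor $K_{\mathfrak A}+H$ is ample and
$$L=K_Y+(1-u)\sum E_i+\pi^*H$$
is big.

For ample $A'$ on $Y$, every effective $S\equiv L+A'$ is admissible. Apply Theorem 4.1, take the infimum over $S$, and let $A'\to0$. This gives $\sigma_E(L+N_Y)\le\sigma_E(L)+\lambda_E$. By convexity,
$$\sigma_{E_i}(L+tN_Y+\pi_*^{-1}B)\le\sigma_{E_i}(L)+t\lambda_{E_i}.\tag{7.1}$$

By (2.1),
$$L+tN_Y+\pi_*^{-1}B=\pi^*(K_{\mathfrak A}+H)+\sum\big(a_{\mathfrak A}(E_i)-u+t\lambda_{E_i}\big)E_i.$$
The last sum is effective and exceptional, so its coefficient at $E_i$ equals the left side of (7.1). Therefore $\sigma_{E_i}(L)\ge a_{\mathfrak A}(E_i)-u>0$.

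Let $X'$ be a $\mathbb Q$-factorial minimal model of $(Y,(1-u)\sum E_i)$ over $X$, which exists by [BCHM]. For sufficiently ample $H$, the transform of $L$ on $X'$ is semiample. So $\sigma_E(L)=0$ for every divisor $E$ on $X'$. Hence all the $E_i$ are contracted, and $X'\to X$ is small. ∎

The second step uses Birkar's theorem on singularities of linear systems [B1, Theorem 1.8], in the following form. Fix a $\mathbb Q$-factorial variety $X$, a number $\epsilon>0$ and a bounded subset of $N^1(X)$. Then there is $\tau>0$ such that $(X,(1+\tau)\Delta)$ is lc whenever $\Delta\ge0$ has class in that subset and $a_{X,\Delta}\ge\epsilon$.

**Lemma 7.2.** *If $X$ is $\mathbb Q$-factorial and klt, $t<1$ and $\inf a_{\mathfrak A}>0$, then $\mathfrak A$ is uniformly klt.*

*Proof.* For $0<s<1$, the structure $\mathfrak A^s=(X,\mathcal F,sB,st)$ has log discrepancy function $a_s=sa_{\mathfrak A}+(1-s)a_X$. So it is uniformly klt, and $a_s\ge2\epsilon$ for some $\epsilon>0$ independent of $s$. Fix an ample divisor $P$ such that all $K_{\mathfrak A^s}+P$ are ample.

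Given $s$ and $E$, Corollary 5.2 yields an effective divisor
$$\Delta\equiv\frac{K_{\mathfrak A^s}+P}{1-st}-K_X$$
with $a_{X,\Delta}\ge\epsilon$ and $a_{X,\Delta}(E)\le1+c\,a_s(E)$.

These classes are bounded, so Birkar's constant $\tau$ is independent of $s$ and $E$. Since $(X,(1+\tau)\Delta)$ is lc,
$$\frac{\tau}{1+\tau}a_X(E)\le a_{X,\Delta}(E)\le\Big(\frac1{2\epsilon}+c\Big)a_s(E).$$
Let $s\to1$. As $a_X$ is comparable to $a_Y$, the lemma follows. ∎

*Proof of Theorem A.* Pull $\mathfrak A$ back to the small model $X'$ of Lemma 7.1. This does not change log discrepancies. By Lemma 7.2 the pulled-back structure is uniformly klt, and hence so is $\mathfrak A$. Corollary 5.2, with $P$ sufficiently ample, shows that $X$ is potentially klt.

If $K_{\mathfrak A}$ is big, its pull-back to $X'$ is polarised. Proposition 6.2 gives a minimal model $X_{\min}$. By Lemma 6.1, the transform of $K_{\mathfrak A}$ on $X_{\min}$ is semiample. Its ample model is the canonical model. In the rational case, the section ring is that of a semiample $\mathbb Q$-divisor, so it is finitely generated. ∎

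*Proof of Theorem C.* Take $B=0$ and $t=k/(k+1)$, and put $D=K_X+kK_{\mathcal F}=(k+1)K_{\mathfrak A}$. Then $a_{\mathfrak A}\ge a_X/(k+1)\ge1/(k+1)$.

Let $\mathfrak A'$ be the induced structure on the $\mathbb Q$-factorial minimal model $X_{\min}$, and let $D'$ be the transform of $D$. Since $a_{\mathfrak A'}\ge a_{\mathfrak A}$, the structure $\mathfrak A'$ is uniformly klt. Corollary 5.2, with $P=K_{\mathfrak A'}$ and $M=0$, gives $\Delta\ge0$ with
$$K_{X_{\min}}+\Delta\sim_{\mathbb R}2D',\qquad a_{X_{\min},\Delta}\ge\frac1{2(k+1)}.$$

Birkar [B2, Theorem 1.1] proved the following. If $L$ is a nef and big integral divisor on an $\epsilon$-lc $n$-fold $Z$, and $L-K_Z$ is pseudo-effective, then $|mL|$ is birational for some $m$ depending only on $n$ and $\epsilon$.

Apply this to $L=2D'$. Since $H^0(X,2mD)=H^0(X_{\min},2mD')$, the theorem follows. ∎
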